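\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{ex}{Example}
\newtheorem*{remark}{Remark}

\renewcommand{\S}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title{Legendrian Surfaces of Cubic Planar Graphs and Their K\'alm\'an Half-Turns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Legendrian surfaces that Treumann and Zaslow associate to 3-connected cubic planar graphs, up to Legendrian isotopy in the standard contact 5-sphere. Two such surfaces are isotopic exactly when the dual triangulations are related by half-turns of quadrilateral regions and possibly a reflection. The isotopies come from a contraction of the square of the K\'alm\'an loop of the Hopf link. We follow this geometric construction with an algebraic proof of the converse, in which the triangulation is recovered from the microlocal monodromies of sheaves. In particular, a cyclically 5-edge-connected graph is determined by its surface, and the chromatic polynomial is not a complete invariant.
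\end{abstract}

\maketitle

\section{Introduction}

Few families of non-loose Legendrian surfaces have been classified up to Legendrian isotopy. A much studied family was introduced by Treumann and Zaslow \cite{TZ}, who attach a Legendrian surface to every cubic planar graph. These are the closed 2-weaves of Casals and Zaslow \cite{CZ}, and they have been examined through sheaves \cite{CZ, SSZ, TZ}, through contact homology \cite{CM}, and as doubles of Lagrangian fillings \cite{HR}. The chromatic polynomial of the dual graph is an isotopy invariant \cite{TZ}, and certain local modifications of a graph amount to connected sums with tori \cite{CZ}. These results leave open the basic question of which graphs give isotopic surfaces. As far as we know, the surfaces have so far been separated only through the chromatic polynomial, and the known coincidences come from connected sums. This article answers the question for all 3-connected graphs.

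We work with the dual graphs. A \emph{triangulation} is a simple triangulation $G$ of the oriented 2-sphere with at least four vertices, taken up to orientation-preserving homeomorphism. Its mirror image is $\overline G$. The dual graphs $\Gamma$ of triangulations are exactly the 3-connected cubic plane graphs. We write $\La(G)\subseteq(\S^5,\xi_{st})$ for the surface of $\Gamma$. If $G$ has vertex set $V$, then $\La(G)$ has genus $|V|-3$.

\subsection{Half-turns and Legendrian isotopy}
Our starting point is the work of Hughes \cite{Hughes} on fillings of $(2,n)$ torus links. He describes the K\'alm\'an loop \cite{Kalman} as a rotation of the triangulated polygon dual to a weave. He then detects this rotation with regular functions $\Delta_{i,j}$ indexed by diagonals, which are units on the chart of any triangulation containing them. We apply both ideas to closed surfaces. Rotation supplies the isotopies, and the units supply the obstruction.

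Let $Q=abcd$ be a 4-cycle in $G$. Cut the sphere along $Q$ and reglue after exchanging $a\leftrightarrow c$ and $b\leftrightarrow d$ on one side. We call the resulting triangulation $G^Q$ the \emph{half-turn} of $G$ along $Q$.

\begin{theorem}\label{thm: main}
The surfaces $\La(G)$ and $\La(G')$ are Legendrian isotopic in $(\S^5,\xi_{st})$ if and only if $G$ is related by a sequence of half-turns to $G'$ or to $\overline{G'}$.
\end{theorem}

The statement resembles the flyping theorem for alternating links \cite{MT}, and the move resembles Conway mutation. Over $Q$ the surface restricts to a Legendrian Hopf link, and a half-turn inserts the square of its K\'alm\'an loop. We show that this loop is contractible.

\subsection{Recovering the triangulation}
The microlocal monodromies of rank one sheaves on $\La(G)$ form a subvariety $X_G$ of the torus $H^1(\La(G);\C^\times)$, the chromatic Lagrangian of \cite{SSZ, TZ}. An \emph{equivalence} is an isomorphism of first homology groups that respects the intersection forms and matches these subvarieties up to translation; see Definition \ref{def: equivalence}. The converse direction of Theorem \ref{thm: main} rests on the following algebraic statement.

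\begin{theorem}\label{thm: torelli}
If there is an equivalence between $G'$ and $G$, then $G'$ and $G$ are related by half-turns.
\end{theorem}

We find the 4-cycles from the Hessians of units, and the edges from the tropicalization of $X_G$. The argument is organized by cutting along 4-cycles, in imitation of the decomposition of a link along Conway spheres \cite{BS}. We record two consequences.

\begin{corollary}\label{cor: consequences}
\begin{enumerate}
\item Suppose that $G$ has no separating cycle of length three or four. Then $\La(G')$ is isotopic to $\La(G)$ only if $G'=G$ or $G'=\overline G$. In particular, non-isomorphic fullerene graphs give non-isotopic surfaces.
\item There are non-isotopic surfaces $\La(G)$ and $\La(G')$ for which the chromatic polynomials agree and the varieties $X_G$ and $X_{G'}$ are isomorphic.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not treat cubic graphs with a bridge or a 2-edge cut. The ambient manifold also matters, since our isotopies leave the neighborhood $J^1\S^2$ in which the weave is drawn. \hfill$\Box$
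\end{remark}

\subsection*{Organization}
Section \ref{sec: prelims} recalls the surfaces and their sheaf invariants. Section \ref{sec: geometric} constructs the isotopies. Section \ref{sec: algebraic} proves Theorem \ref{thm: torelli} for triangulations without separating triangles. Section \ref{sec: combinatorics} treats connected sums and completes the proofs.

\section{Preliminaries on weave surfaces and their invariants}\label{sec: prelims}

\subsection{Legendrian weaves}
A cubic graph $\Gamma\subseteq\S^2$ determines a Legendrian surface in $J^1\S^2$. Its front has two sheets, which cross over the edges of $\Gamma$ and have a $D_4^-$ singularity over each vertex. We scale the surface close to the zero section and place it in a standard neighborhood of the Legendrian sphere $\R^3\cap\S^5$, where $\S^5\subseteq\C^3$. The result is $\La(G)$. Its isotopy class depends only on the planar isotopy class of $\Gamma$ \cite{CZ, TZ}.

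\subsection{Units and microlocal monodromy}
Let $\mathcal M_G$ be the space of maps $z\colon V\to\PP^1$ with $z_u\ne z_w$ for every edge $uw$, modulo $PGL_2$. It is a smooth variety. Choose vectors in $\C^2$ representing the $z_u$, and put $\Delta_{uw}=\det(z_u,z_w)$. We will ignore the signs that come from ordering $u$ and $w$.

A \emph{weighting} assigns a number $c_e$ to each edge so that the weights at every vertex sum to zero. Let $H_G$ be the lattice of integral weightings, which has rank $2|V|-6$. Each $c\in H_G$ defines a unit $\Delta^c=\prod_e\Delta_e^{c_e}$ on $\mathcal M_G$. A 4-cycle $Q$ carries an alternating weighting $y_Q$ with weights $\pm1$, defined up to sign. Its unit is a cross-ratio.

For an edge $e$, let $\ga_e$ be the alternating weighting on the quadrilateral formed by the two faces at $e$. It has weight $+1$ on the edges that follow $e$ counterclockwise in these faces. The cross-ratios $\Delta^{\ga_e}$ determine a configuration one face at a time. Hence the units embed $\mathcal M_G$ as a closed subvariety
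$$X_G\subseteq\Hom(H_G,\C^\times).$$

\begin{proposition}[{\cite[Section 4]{TZ}, \cite[Sections 5 and 7]{CZ}, \cite{GKS}}]\label{prop: sheaves}
\begin{enumerate}
\item The cycles lying over the edges of $\Gamma$ generate $H_1(\La(G);\Z)$. Sending them to the corresponding $\ga_e$ identifies this group with $H_G$. The intersection form becomes the nondegenerate skew form $\om$ with
$$\om(\ga_e,c)=c_e.$$
The real linear relations among the $\ga_e$ are spanned by the relations $\sum_{e\ni u}\ga_e=0$.
\item The microlocal rank one sheaves on $\La(G)$ are parametrized by $\mathcal M_G$. Their microlocal monodromy along $\ga_e$ is $\pm\Delta^{\ga_e}$.
\item A Legendrian isotopy induces a bijection of such sheaves. It respects microlocal monodromy up to a fixed character with values $\pm1$.
\end{enumerate}
\end{proposition}

Here we remove a point from $\S^5$, which a generic isotopy avoids, and use compactly supported sheaves on $\R^3$. The front of $\La(G)$ then has a central chamber with stalk $\C^2$. The point $z_u$ is the kernel of the map from this stalk to the stalk over the face of $\Gamma$ dual to $u$.

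\begin{definition}\label{def: equivalence}
An \emph{equivalence} is an isomorphism $\Phi\colon H_{G'}\to H_G$ that preserves $\om$ and whose induced map of tori carries $X_G$ onto a translate of $X_{G'}$.
\end{definition}

Passing to $\overline G$ leaves $H_G$ and $X_G$ unchanged and replaces $\om$ by $-\om$. An isotopy between $\La(G')$ and $\La(G)$ therefore gives an equivalence from $G'$ or $\overline{G'}$ to $G$.

From now on, spans and orthogonal complements are taken in $H_G\otimes\R$. We call a set of vectors \emph{connected} if it is connected under the relation $\om\neq0$. Note that $\om(\ga_e,\ga_f)\ne0$ exactly when $e$ and $f$ are distinct edges of a common face. Thus the set of all $\ga_e$ is connected.

\subsection{Combinatorics of triangulations}
A cycle is \emph{separating} if there are vertices strictly on both of its sides. A triangulation is \emph{prime} if it has no separating triangle. Cutting along all separating triangles writes any triangulation as an iterated sum of oriented prime ones. Here a \emph{sum} $G_1\#G_2$ is formed by removing a face from each summand and gluing along the boundaries.

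\begin{lemma}\label{lem: sum}
If $G=G_1\#G_2$, then $H_G=H_{G_1}\oplus H_{G_2}$ orthogonally and $X_G=X_{G_1}\times X_{G_2}$. The space $H_{G_i}\otimes\R$ is spanned by the $\ga_f$ for the edges $f$ of $G_i$ off the common triangle.
\end{lemma}

\begin{proof}
Any three vertex sums with even total are produced by unique integer weights on a triangle. Hence a weighting on $G$ splits uniquely. In particular, a weighting on $G_i$ that vanishes off the triangle is zero, which gives the last claim by the nondegeneracy of $\om$. These $\ga_f$ are the same in $G_i$ and in $G$, so the forms agree and the sum is orthogonal. Placing the triangle at $0,1,\infty$ splits $\mathcal M_G$ as a product.
\end{proof}

Let $G$ be prime and different from the tetrahedron. Then every triangle is a face, no vertex has degree three, and $G$ contains no $K_4$. A 4-cycle is separating exactly when it has no chord. A half-turn along such a cycle preserves primality, since every triangle lies on one side of it.

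By a \emph{disk} we mean a closed disk $D$ bounded by a separating 4-cycle $Q$. We write $D^c$ for the other disk and $\inn D$ for the set of interior vertices. Let $A_D$ be the space of real weightings supported on the edges of $D$, including $Q$.

\begin{lemma}\label{lem: disks}
Let $D$ have $i$ interior vertices.
\begin{enumerate}
\item $A_D$ has dimension $2i+1$. It is spanned by the vectors $\ga_f$ of the $3i+1$ interior edges of $D$. These form a connected set, and no other $\ga_f$ lies in $A_D$.
\item We have $A_D^\perp=A_{D^c}$, $A_D\cap A_{D^c}=\R y_Q$ and $A_D+A_{D^c}=y_Q^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
The disk has $3i+5$ edges and $i+4$ vertices, and it is connected and not bipartite. This gives the dimension. The interior $\ga_f$ lie in $A_D$, and their orthogonal complement is $A_{D^c}$. Comparing dimensions shows that they span $A_D$, and (2) follows. Since $Q$ has no chord, every face of $D$ has at least two interior edges, and the same holds for $D^c$. This gives the remaining claims of (1).
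\end{proof}

\section{Isotopies of Legendrian surfaces}\label{sec: geometric}

This section proves the geometric half of Theorem \ref{thm: main}.

\begin{proposition}\label{prop: isotopy}
For any triangulation $G$ and any 4-cycle $Q$, the surfaces $\La(G)$, $\La(\overline G)$ and $\La(G^Q)$ are Legendrian isotopic.
\end{proposition}

We first describe the relevant loop. Let $L_\pm\subseteq\C^2$ be the Lagrangian planes that are the graphs of $\pm\varepsilon\operatorname{diag}(1,-1)$ over $\R^2$, and let $\la=(L_+\cup L_-)\cap\S^3$. Let $R_t\in SO(2)\subseteq U(2)$ be rotation by $t$. Identify a neighborhood of $\R^2\cap\S^3$ with a neighborhood of the zero section in $J^1\S^1$, preserving the contact forms and the action of $SO(2)$.

For small $\varepsilon$, the components of $\la$ are 1-jets of functions whose difference is a nonzero multiple of $\varepsilon\cos2\theta$, up to an error $O(\varepsilon^2)$ in $C^1$. Thus $\la$ is the two-stranded braid with four crossings. Rotation by $\pi/2$ is its K\'alm\'an loop, as in \cite{Hughes}.

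\begin{lemma}\label{lem: loop}
The loop $R_t\la$, $0\le t\le\pi$, is contractible in the space of unparametrized Legendrian links in $\S^3$.
\end{lemma}

\begin{proof}
Any two transverse Lagrangian planes meet $\S^3$ in a Legendrian link. It therefore suffices to contract $(R_tL_+,R_tL_-)$ among ordered transverse pairs. Projection to the first plane is a fibration over the Lagrangian Grassmannian, and its fibers are affine spaces. The loop $R_tL_+$ is contractible, since it consists of graphs of symmetric matrices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: isotopy}]
A reflection in $O(3)\subseteq U(3)$ acts on an equivariant neighborhood of $\R^3\cap\S^5$ by its lift to $J^1\S^2$. It carries $\La(G)$ to $\La(\overline G)$, and $U(3)$ is connected. This proves the claim for $\overline G$.

For the half-turn, write points of $\S^5$ as $(\zeta_1,\zeta_2,\zeta_3)$. Dividing by $|(\zeta_1,\zeta_2)|$ identifies the complement of the circle $\zeta_1=\zeta_2=0$ with $\S^3\times\C$. If $q+ip$ is the coordinate on $\C$, the contact form becomes a multiple of $\alpha_0+\frac12(q\,dp-p\,dq)$, where $\alpha_0$ is the standard form on $\S^3$. Flowing the first factor along the Reeb field for time $-pq/2$ changes this to
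$$\alpha_0-p\,dq.$$
The real sphere minus its poles is $\S^1\times\{p=0\}$. Over the band $|q|\le1$, we take its standard neighborhood to be the product of our neighborhood of $\S^1$ with $T^*[-1,1]$.

A path $\la_q$ of Legendrian links in $\S^3$ has a \emph{trace}
$$\{(x,q,p): x\in\la_q,\ p=\alpha_0(\partial_qx)\},$$
which is an embedded Legendrian surface; compare \cite{EK}. A homotopy of paths gives a Legendrian isotopy of traces. No bound on $p$ is required, since all of $\S^3\times\C$ is available.

Isotope $G$ so that $Q$ is the equator and $\Gamma$ meets the band in four meridians through the crossings of $\la$. Over the band, we may take $\La(G)$ to be the trace of the constant path $\la$. The graph dual to $G^Q$ is obtained by keeping both caps and letting the four meridians spiral through the angle $\pi$. Hence $\La(G^Q)$ is obtained by replacing this trace with that of $R_{t(q)}\la$, where $t(q)$ runs from $0$ to $\pi$ within $|q|<\frac12$. For a thin weave, the rest of the surface misses the region $\S^3\times\{|q|\le\frac12\}$. Lemma \ref{lem: loop} now gives an isotopy supported in this region.
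\end{proof}

\begin{ex}
Join two poles to four vertices $u_1,\dots,u_4$, dividing the sphere into four quadrilaterals. Fill two of them with the edge $u_ju_{j+1}$. Fill each of the other two with a path of length three between the poles, whose two inner vertices are joined to both $u_j$ and $u_{j+1}$. The two larger regions can be adjacent or opposite, and a half-turn passes from one arrangement to the other. Both triangulations are prime. They are not isomorphic, since they have three and two vertices of degree six, respectively. Their surfaces, of genus seven, are Legendrian isotopic. \hfill$\Box$
\end{ex}

\section{Algebraic Proof of Theorem \ref{thm: torelli} for prime triangulations}\label{sec: algebraic}

The goal of this section is the following special case of Theorem \ref{thm: torelli}.

\begin{proposition}\label{prop: prime}
Prime triangulations that admit an equivalence are related by half-turns.
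\end{proposition}

We modify $G$ by half-turns in two stages. The first makes the 4-cycles of $G'$ correspond to 4-cycles of $G$, and the second makes the edges correspond.

\subsection{The tropical fan}
In this subsection $G$ is any triangulation. Let $\Sigma_G$ be the tropicalization of $X_G$. We regard it as a subset of $H_G\otimes\R$ by identifying a vector $v$ with the functional $\om(v,\cdot)$. An equivalence carries $\Sigma_{G'}$ to $\Sigma_G$. We use two standard facts \cite[Section 3.2]{MS}. First, the tropicalization is the set of valuation vectors of points over an algebraically closed valued field $K\supseteq\C$ with value group $\R$. Second, it commutes with monomial maps.

For $S\subseteq V$, put $v_S=\sum_{e\subseteq S}\ga_e$. The vertex relations give
\begin{equation}\label{eq: vS}
v_S=v_{V\setminus S}=-\tfrac12\sum_{e\text{ leaving }S}\ga_e.
\end{equation}
For any 4-cycle $Q$, adding up its weights gives
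\begin{equation}\label{eq: pairing}
\om(v_S,y_Q)=\begin{cases}\pm1&\text{if $S\cap Q$ consists of two consecutive vertices,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Apply this to the quadrilateral around an edge $f$. The weight of $v_S$ on $f$ is $\pm1$ if $S$ contains exactly one end of $f$ and exactly one of the two vertices opposite $f$. It is zero otherwise.

Call $S$ a \emph{bond} if $S$ and $V\setminus S$ each have at least two vertices and induce connected subgraphs. We identify a bond with its complement. The edges leaving a bond are dual to a simple cycle $\partial S$ in $\Gamma$. Two bonds are \emph{compatible} if a side of one contains a side of the other.

\begin{lemma}\label{lem: fan}
$\Sigma_G$ is the support of a simplicial fan. Its cones are spanned by the $v_S$, with $S$ running through a family of pairwise compatible bonds.
\end{lemma}

\begin{proof}
After a perturbation and a M\"obius transformation, a $K$-point has distinct coordinates $z_u\in K$ of nonnegative valuation. By the ultrametric inequality,
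$$\ord(z_u-z_w)=\sum_{S\ni u,w}t_S$$
for weights $t_S\ge0$ on a family of nested or disjoint sets. Every such weighted family occurs. The corresponding point of $\Sigma_G$ is $\sum t_Sv_S$.

For each $S$, draw the normal curves that cross exactly the edges leaving $S$, once each. All these curves can be drawn disjointly. Each one either encircles a single vertex and contributes zero to \eqref{eq: vS}, or equals $\partial T$ for a bond $T$. So the point lies in one of the stated cones. Conversely, compatible bonds have sides that are nested or disjoint, so each such cone lies in $\Sigma_G$.

It remains to see that the expression is unique. By \eqref{eq: vS}, the point determines the intersection numbers of the weighted curves with the edges, up to multiples of those of small circles around vertices. A weighted normal multicurve is determined by its intersection numbers. It contains no such circle exactly when the least corner weight at each vertex is zero. This fixes the multiples.
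\end{proof}

This is the usual description of measured laminations, as in \cite{FG}. The fan structure need not be preserved by an equivalence, so we single out the rays that can be seen in the support. The \emph{local cone} at $v\in\Sigma_G$ is the set of $w$ such that $v+\varepsilon w\in\Sigma_G$ for all small $\varepsilon>0$. Its \emph{lineality space} consists of the translations that preserve it.

\begin{definition}
A \emph{corner} of $\Sigma_G$ is a primitive integral vector $v\in\Sigma_G$ whose local cone has lineality space $\R v$.
\end{definition}

\begin{lemma}\label{lem: corners}
\begin{enumerate}
\item Every corner is $v_S$ for a bond $S$ such that neither $G[S]$ nor $G[V\setminus S]$ has a cut vertex.
\item No nonzero translation preserves $\Sigma_G$.
\item If $G$ is prime, then every $\ga_e$ is a corner. If moreover $|V|>4$, there is an isomorphism $\ga_e^\perp/\R\ga_e\cong H_{G/e}\otimes\R$ that preserves $\om$ and identifies the local cone at $\ga_e$, modulo $\R\ga_e$, with $\Sigma_{G/e}$.
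\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the relative interior of a cone of Lemma \ref{lem: fan}, the lineality space contains the span of that cone. So a corner is a positive multiple of some $v_S$. It equals $v_S$, because the nonzero weights of $v_S$ are $\pm1$.

Suppose that $u$ is a cut vertex of $G[S]$. Let $S_1$ consist of $u$ and one component of $G[S]-u$. Since $G$ is 3-connected, $S_1$ is a bond, so $v_{S_1}$ is independent of $v_S$. A point of $\Sigma_G$ near $v_S$ comes from a configuration in which differences within $S$ have order at least $\frac12$ and edges leaving $S$ have order zero. Dilate the points of $S_1$ about $z_u$ by a scalar of small order $\varepsilon$, of either sign. This changes the point by $\varepsilon v_{S_1}$. Hence $v_S$ is not a corner.

(2) Let $u$ have neighbors $w_1,\dots,w_m$ in cyclic order, and put $z_u=\infty$. The differences $d_i=z_{w_{i+1}}-z_{w_i}$ satisfy $\sum d_i=0$ and are otherwise generic. Their consecutive ratios are the cross-ratios of the edges at $u$. Hence $\Sigma_G$ projects onto a standard tropical hyperplane, which has no translation symmetry. A translation preserving $\Sigma_G$ is thus orthogonal to every $\ga_e$.

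(3) For the tetrahedron, $\Sigma_G$ consists of the three rays through the $\ga_e$. Otherwise $G/e$ is a triangulation, in which each face at $e$ has collapsed to an edge. The space $\ga_e^\perp$ consists of the weightings with $c_e=0$. Push these forward to $G/e$, adding the weights of merged edges. The kernel is $\R\ga_e$, so the map is onto by dimension.

The map sends $\ga_f$ to $\ga_f$ if $f$ is not on a face at $e$. It sends $\ga_g+\ga_h$ to the vector of the merged edge if $e,g,h$ bound a face. The formula $\om(\ga_f,c)=c_f$ then shows that it preserves $\om$. The other bonds compatible with $e$ correspond to the bonds of $G/e$, and $v_T$ maps to $v_T$. This identifies the local cone, and (2) for $G/e$ shows that $\ga_e$ is a corner.
\end{proof}

\subsection{The half-turn action on weightings}
For the rest of the section, triangulations are prime. The only prime triangulations with fewer than seven vertices are the tetrahedron and the octahedron. The rank of $H_G$ determines $|V|$, so we may assume that $|V|\ge7$.

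Let $D$ be a disk with boundary $Q=abcd$, and let $e=ab$. Put
$$\ga_e^D=v_{\{a,b\}\cup\inn D}.$$
Let $x$ be the third vertex of the face of $D^c$ on $ab$. Let $x'$ be the third vertex of the face of $D$ on $cd$. By \eqref{eq: pairing}, $\ga_e^D$ is the alternating weighting on the hexagon $a\,x\,b\,c\,x'\,d$ that agrees with $\ga_e$ on $ax$.

\begin{lemma}\label{lem: turn}
Form $G^Q$ by turning $D$ and keeping $D^c$ fixed. There is an equivalence $H_{G^Q}\to H_G$ with the following properties. It carries a weighting supported on $D$ or on $D^c$ to the same weighting on that disk. For each edge $e$ of $Q$, it carries $\ga_e$ to $\ga_e^D$.
\end{lemma}

\begin{proof}
Since $z_a,z_c\notin\{z_b,z_d\}$, there is a unique M\"obius involution $J$ exchanging $z_a\leftrightarrow z_c$ and $z_b\leftrightarrow z_d$. If the two points of a pair coincide, they form a fixed point of $J$. The involution depends regularly on the configuration. Applying it to the vertices of $\inn D$ gives an isomorphism $\mathcal M_G\to\mathcal M_{G^Q}$, which preserves the units supported on either disk.

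Write $(uw)=\Delta_{uw}$. Up to inversion, the new cross-ratio of $ab$ is
$$\frac{(a\,x)\,(b\ Jx')}{(b\,x)\,(a\ Jx')}=\pm\frac{(a\,x)(b\,c)(d\,x')}{(b\,x)(c\,x')(d\,a)}.$$
To see this, apply $J$ to the cross-ratio $(b\ Jx')(a\,d)/\big((a\ Jx')(b\,d)\big)$. The right-hand side is the unit of the hexagon. Thus units pull back to units as stated, and the same holds for the inverse map.

The resulting isomorphism of lattices changes no weight off $Q$, and it fixes $\ga_f$ for $f\notin Q$. It therefore preserves $\om(\ga_f,\cdot)$ for these $f$. Such $\ga_f$ span a hyperplane, so it preserves the skew form $\om$.
\end{proof}

Whenever we apply a half-turn to $G$, we transport $\Phi\colon H_{G'}\to H_G$ using this lemma.

\subsection{Locating the 4-cycles}
Two separating 4-cycles are \emph{non-crossing} if one lies in a disk bounded by the other. A disk $D'$ of $G'$ is \emph{aligned} if $\Phi(A_{D'})=A_D$ for some disk $D$ of $G$. In that case the complementary disks are also aligned, and $\Phi(y_{\partial D'})=\pm y_{\partial D}$.

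\begin{proposition}\label{prop: align}
Let $\mathcal Q'$ be a family of pairwise non-crossing separating 4-cycles of $G'$. After half-turns on $G$, every disk bounded by a member of $\mathcal Q'$ is aligned.
\end{proposition}

The proof uses two lemmas.

\begin{lemma}\label{lem: sides}
Let $Q$ be a separating 4-cycle, and let $v_S$ be a corner with $\om(v_S,y_Q)=0$. After possibly replacing $S$ by its complement, all edges of $G[S]$ are interior to one disk $D$ bounded by $Q$. In particular, $v_S\in A_D$. If $v_S\notin\R y_Q$, then $S$ can be taken to have at most one vertex on $Q$.
\end{lemma}

\begin{proof}
We may assume that $|S\cap Q|\le2$. If $|S\cap Q|\le1$, the claim holds because $G[S]$ is connected and has no cut vertex.

Otherwise $S\cap Q=\{a,c\}$ is a pair of opposite vertices, by \eqref{eq: pairing}. A path in $S$ joins $a$ to $c$ through one disk $D$. A path in $V\setminus S$ must then join $b$ to $d$ through $D^c$. If $S$ met $\inn D^c$, this second path would make $a$ or $c$ a cut vertex of $G[S]$. So $S\subseteq D$, and likewise $V\setminus S\subseteq D^c$. Hence $v_S\in A_D\cap A_{D^c}=\R y_Q$.
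\end{proof}

\begin{lemma}\label{lem: hessian}
Let $Q'$ be a separating 4-cycle of $G'$, and put $y=\Phi(y_{Q'})$. Then all weights of $y$ lie in $\{0,\pm1\}$. Its support $Z$ is a complete bipartite graph $K_{2,2r}$. If $r=1$, then $Z$ is a separating 4-cycle.
\end{lemma}

\begin{proof}
Each $\ga_e$ is a corner, so $\Phi^{-1}\ga_e$ is some $v_S$. The bound on the weights follows from \eqref{eq: pairing}. In particular, all degrees in $Z$ are even.

Write $Q'=abcd$. By the Pl\"ucker relation, the cross-ratio of $Q'$ is a constant plus a unit times $(z_a-z_c)(z_b-z_d)$. Since $Q'$ has no chord, there are configurations with $z_a=z_c$ and $z_b=z_d$. At these, the cross-ratio has a critical point with Hessian of rank two. The same must therefore happen for
$$F=\log\Delta^y=\sum_{uw\in Z}y_{uw}\log(z_u-z_w)$$
at some configuration of $G$, which we place in $\C\subseteq\PP^1$.

If $u$ has exactly two neighbors $w,w'$ in $Z$, then $\partial F/\partial z_u=0$ forces $z_w=z_{w'}$. Thus:
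\begin{equation}\label{eq: degree two}
\text{the neighbors of a vertex of degree two in $Z$ are not adjacent in $G$.}
\end{equation}
This already proves the last claim.

The off-diagonal entries of the Hessian are $y_{uw}/(z_u-z_w)^2$, so their support is $Z$. We now use the description of graphs of symmetric matrices of rank two \cite{BHL}, which we recall. The Hessian has the form $\alpha\beta^{\sf T}+\beta\alpha^{\sf T}$. For a vertex $u$ of $Z$, put $\rho_u=\alpha_u/\beta_u\in\PP^1$. Distinct vertices $u,w$ are non-adjacent in $Z$ exactly when $\rho_u=-\rho_w$. Group the vertices into blocks according to the set $\{\rho_u,-\rho_u\}$. Vertices in different blocks are adjacent. Each block induces either an independent set or at most two disjoint cliques.

Recall that $G$ has no $K_4$ and that each edge lies in two triangles. We consider the possible numbers of blocks.
\begin{enumerate}
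\item With one block, $Z$ is a union of cliques of size at most three. This contradicts evenness or \eqref{eq: degree two}.
\item With three or more blocks, there are exactly three, each independent and of size at most two. Evenness and \eqref{eq: degree two} leave only $K_{2,2,2}$. Then $G$ is the octahedron, which we have excluded.
\item With two blocks, suppose that the first contains an edge. Then the second is independent and of size at most two, and cliques in the first have size at most two. An end of that edge has degree three, or has degree two and lies in a triangle. Both are impossible.
\end{enumerate}
So $Z$ is complete bipartite. It is planar with even degrees, and hence equals $K_{2,2r}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: align}]
We treat the cycles $Q'\in\mathcal Q'$ one at a time. Let $y$ and $Z=K_{2,2r}$ be as in Lemma \ref{lem: hessian}, and suppose that $r\ge2$. Call the two vertices of high degree $p,p'$, and list the others as $u_1,\dots,u_{2r}$ in cyclic order. The graph $Z$ cuts the sphere into quadrilateral regions $T_j$ with boundaries $p\,u_j\,p'\,u_{j+1}$. Let $y_j$ be the alternating weighting on $\partial T_j$ that is $+1$ on $pu_j$. Then $y=\sum m_jy_j$ for integers $m_j$, and its weight on $pu_j$ is $m_j-m_{j-1}$.

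The cycle $p\,u_j\,p'\,u_{j+2}$ is separating. The half-turn along it exchanges $T_j$ and $T_{j+1}$. By Lemma \ref{lem: turn}, each region keeps its own weighting $y_j$, and hence its coefficient $m_j$. We may therefore sort the regions so that the $m_j$ are nondecreasing. One edge then has weight $\pm(\max m_j-\min m_j)$. Lemma \ref{lem: hessian} applies to the new triangulation, so this difference is one. Thus $y=\pm y_Q$ for a separating 4-cycle $Q$.

These half-turns preserve earlier alignments. Indeed, a cycle treated earlier bounds a disk $D_1'$ lying on one side of $Q'$. Then $y$ is orthogonal to $A_{D_1}$, so it vanishes on the interior edges of $D_1$. Hence $D_1$ lies in one region $T_j$ and moves with it.

Finally, let $D$ be a disk bounded by $Q$. The vectors of its interior edges are corners orthogonal to $y$. By Lemma \ref{lem: sides}, each has its preimage in $A_{D'}$ or $A_{D'^c}$, where $D'$ and $D'^c$ are bounded by $Q'$. These spaces are orthogonal and our vectors form a connected set. So $\Phi^{-1}A_D$ lies in one of the two. The same holds for $D^c$. By Lemma \ref{lem: disks}(2), the two disks go to different sides and both inclusions are equalities.
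\end{proof}

\subsection{Locating the edges}
Choose a \emph{maximal} family $\mathcal Q'$ of pairwise non-crossing separating 4-cycles of $G'$, and align it. For a disk $D'$ bounded by a member, write $D$ for its partner in $G$. By Lemma \ref{lem: disks}(1), the correspondence preserves inclusions of disks and numbers of interior vertices.

Fix a face of $G'$. A disk bounded by a member of $\mathcal Q'$ is \emph{inner} if it does not contain this face. Let $E'$ be an inner disk or the whole sphere. The \emph{holes} of $E'$ are the maximal inner disks properly contained in $E'$, together with $E'^c$ if $E'$ is a disk. The \emph{piece} $P'$ of $E'$ is the graph that remains when the interiors of the holes are deleted.

A piece has at least five vertices. A separating 4-cycle contained in $P'$ crosses no member of $\mathcal Q'$, so by maximality it bounds a hole. The partner disks cut out a piece of $G$ with the same number of vertices as $P'$.

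\begin{lemma}\label{lem: edge}
Let $e'$ be an edge of a piece $P'$. Let $D_j'$, $j\in J$, be the holes whose boundary contains $e'$, so that $|J|\le2$. Then $\Phi\ga_{e'}=v_S$, where $S$ consists of the two ends of an edge $e$ and some vertices of $\bigcup_{j\in J}\inn D_j$. For any hole $D_k'$ of $P'$, the edge $e$ lies on $\partial D_k$ if and only if $e'$ lies on $\partial D_k'$.
\end{lemma}

\begin{proof}
Put $v=\Phi\ga_{e'}$. It is a corner, so $v=v_S$ as in Lemma \ref{lem: corners}(1). By \eqref{eq: pairing}, $S$ meets $\partial D_j$ in a single edge $e_j$ for each $j\in J$. The last claim will follow from the first by the same formula.

The triangulation $G'/e'$ is a sum of triangulations coming from the disks $D_j'$ and one further summand $G^*$. We obtain $G^*$ by deleting the interiors of the $D_j'$, $j\in J$, and contracting $e'$.

\smallskip
\emph{Case 1: $G^*$ is prime.} By Lemmas \ref{lem: sum} and \ref{lem: corners}, the local cone at $\ga_{e'}$, modulo $\ga_{e'}$, is a product with factor $\Sigma_{G^*}$. The edge vectors of $G^*$ are corners of this product. Let $w$ be the image under $\Phi$ of a lift of one of them. Then the local cone at $v+\varepsilon w$ has a two-dimensional lineality space. So this point lies in a cone spanned by $v_S$ and one other compatible bond. Consequently $w$ lies in $L_S$ or in $L_{V\setminus S}$, where $L_S$ is the span of the $\ga_f$ with $f\subseteq S$.

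These two spaces contain $v$. They are orthogonal, because no face has an edge in each. The edge vectors of $G^*$ form a connected set, so after renaming the sides, all the vectors $w$ lie in $L_{V\setminus S}$. Thus $L_S$ is orthogonal to $v$ and to all the $w$. By Lemma \ref{lem: sum}, the other summands of $G'/e'$ are spanned by images of vectors in the $A_{D_j'}$. We conclude that
\begin{equation}\label{eq: small side}
L_S\subseteq\R v+\sum_{j\in J}A_{D_j}.
\end{equation}

If $|S|=2$, we are done. Otherwise $G[S]$ is 2-connected with connected complement, so it is a triangulated polygon made of faces of $G$. Suppose that one of these faces lies outside all the $D_j$. It has an edge $f$ different from the $e_j$, and this edge lies in no $D_j$. Every weighting on the right of \eqref{eq: small side} vanishes on $f$. However, the vector of another edge of the same face lies in $L_S$ and does not vanish on $f$. This is a contradiction.

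So all faces of $G[S]$ lie in the disks $D_j$. If they lie in two disks, these share an edge of $G[S]$. If they lie in one disk, all of $S$ does. In either case the $e_j$ coincide, and their ends are the only vertices of $S$ outside the interiors.

\smallskip
\emph{Case 2: $G^*$ has a separating triangle.} This triangle lifts to a separating 4-cycle $R$ through $e'$. It avoids the interiors of the $D_j'$, $j\in J$, and bounds none of them. So $R$ is not contained in $P'$, and it enters a hole $D_0'$ whose boundary $abcd$ does not contain $e'$.

Neither $R$ nor $abcd$ has a chord. Hence, after relabeling, $R=a\,x\,c\,u$ with $x\in\inn D_0'$, $u\notin D_0'$ and $e'=au$. The edge $uc$ has both ends in $P'$, so it belongs to $P'$. The cycles $abcu$ and $adcu$ thus lie in $P'$. On its side away from $D_0'$, each bounds either a hole or two faces. So $P'$ has exactly five vertices, and every hole other than $D_0'$ is one of the $D_j'$, $j\in J$.

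The vector $v$ lies in $A_{D_0^c}$ and not in $A_{D_0}$, by Lemma \ref{lem: disks}(1) applied in $G'$. By Lemma \ref{lem: sides}, we may assume that $S$ misses $\inn D_0$ and has at most one vertex on $\partial D_0$. The partner piece also has five vertices. So $S$ has at most two vertices outside $\bigcup_{j\in J}\inn D_j$, which proves the claim.
\end{proof}

We write $S(e')$ for the set in Lemma \ref{lem: edge}. Call a disk $D'$ \emph{matched} if $\Phi$ carries the vectors of its interior edges onto those of the interior edges of $D$.

\begin{lemma}\label{lem: coherent}
Let $D'$ be a matched hole of a piece $P'$. Either $S(e')\cap\inn D=\emptyset$ for all four edges $e'$ of $\partial D'$, or $\inn D\subseteq S(e')$ for all four.
\end{lemma}

\begin{proof}
Fix $e'$ and put $S=S(e')$, so that $S\cap\partial D=e$. The vector $\ga_{e'}$ pairs nontrivially with exactly two interior edges of $D'$, and these share a face. Since $D'$ is matched, $v_S$ has nonzero weight on exactly two interior edges of $D$, and these also share a face.

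The cycle $\partial S$ crosses $D$ in one arc, between the two sides adjacent to $e$. In each face that it traverses, it cuts off one vertex, which we call the pivot. By \eqref{eq: pairing}, the weight on a crossed edge is nonzero exactly when the pivot changes there. The sequence of pivots is therefore $u,\dots,u,x,u',\dots,u'$, where $u$ and $u'$ lie on $\partial D$ and on the same side of $\partial S$. The arc thus runs alongside the boundary edge $\bar e=uu'$. There are two possibilities:
\begin{itemize}
\item $\bar e=e$ and $S\cap\inn D=\emptyset$, in which case we put $\theta(e')=0$;
\item $\bar e$ is opposite to $e$ and $\inn D\subseteq S$, in which case we put $\theta(e')=1$.
\end{itemize}
The edge $\bar e$ determines the two nonzero interior weights. So distinct edges $e'$ give distinct edges $\bar e$. We can write
$$\Phi\ga_{e'}=\begin{cases}\ga_e+\kappa(e')&\text{if }\theta(e')=0,\\ \ga_e^D+\kappa(e')&\text{if }\theta(e')=1,\end{cases}$$
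where $\kappa(e')\in A_{D_k}$ if $e'$ lies on a second hole $D_k'$, and $\kappa(e')=0$ otherwise. It remains to show that $\theta$ is constant.

First let $e'$ and $f'$ be opposite edges of $\partial D'$. They pair equally with $y_{\partial D'}$, so $e$ and $f$ are equal or opposite. Suppose that $e=f$. By Lemma \ref{lem: edge}, $e'$ and $f'$ then lie on the same holes. Two different holes cannot share opposite edges, so $\kappa(e')=\kappa(f')=0$. It follows that $\ga_{e'}-\ga_{f'}\in A_{D'}$. This is false, since that weighting is nonzero on the face outside $D'$ at $e'$. So $e$ and $f$ are opposite. As $\bar e\ne\bar f$, we get $\theta(e')=\theta(f')$.

Next, $P'$ is connected and has more than four vertices. So some vertex of $\partial D'$ has degree at least three in $P'$. Let $e'$ and $f'$ be the two edges of $\partial D'$ at this vertex. They lie on no second common hole. They pair with $y_{\partial D'}$ with opposite signs, so $e$ and $f$ are adjacent on $\partial D$.

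Suppose that $\theta(e')=0$ and $\theta(f')=1$. Spaces belonging to different holes are orthogonal. By the last claim of Lemma \ref{lem: edge}, we also have $\kappa(e')\perp\ga_f$ and $\kappa(f')\perp\ga_e$. Therefore
$$\om(\ga_{e'},\ga_{f'})=\om(\ga_e,\ga_f^D)=\pm1,$$
because the hexagon of $\ga_f^D$ contains $e$. But $e'$ and $f'$ share no face, so the left-hand side is zero. By symmetry, $\theta(e')=\theta(f')$. Together with the previous paragraph, this shows that $\theta$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: prime}]
We match the inner disks in increasing order of size, and treat the whole sphere last. Let $E'$ be the next one, with piece $P'$. Its inner holes are already matched. For each inner hole $D'$ in the second alternative of Lemma \ref{lem: coherent}, turn the disk $D$.

By Lemma \ref{lem: turn}, this replaces $\ga_e^D$ by $\ga_e$ on $\partial D$ and fixes the vectors of all other edges. It therefore removes $\inn D$ from the four sets $S(e')$. All alignments and all earlier matchings are preserved.

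After these half-turns, Lemma \ref{lem: edge} shows that $\Phi$ carries the vector of every interior edge of $E'$ to the vector of an edge. If $E'$ is a disk, these edges are interior to $E$ by Lemma \ref{lem: disks}(1). The numbers of interior edges agree, so $E'$ is matched.

At the last step we obtain a bijection between the edges of $G'$ and those of $G$ that preserves $\om$. There are no vertices of degree three. So the faces are exactly the triples of edges that pairwise have $\om\ne0$, and the signs give their orientations. The bijection is thus an orientation-preserving isomorphism of triangulations.
\end{proof}

\section{Combinatorial Characterizations}\label{sec: combinatorics}

We now pass from prime triangulations to arbitrary ones. No further move is needed, because half-turns along 4-cycles with a chord already rearrange sums.

\subsection{Sliding a summand}

\begin{lemma}\label{lem: slide}
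The class of a triangulation under half-turns is determined by the multiset of classes of its oriented prime summands.
\end{lemma}

\begin{proof}
Let $B$ be prime and glued into a face $abc$ of a triangulation $G$. Let $bcd$ be an adjacent face. The half-turn along $abdc$ slides $B$ into the face $bcd$. In this way we can reach any face of $G$. Exchanging the roles of $G$ and $B$, we can also use any face of $B$.

It remains to compare the three rotations of the gluing. Slide $G$ through the faces around a vertex $u$ of $B$. Each slide shifts by one step the corner of the removed face of $G$ that is attached to $u$. A full circuit therefore rotates the gluing by $\deg u$ thirds of a turn. If $B$ is not the tetrahedron, it has a vertex of degree four or five, and we obtain all three rotations. If $B$ is the tetrahedron, the three results are isomorphic.

So the class of $G\#B$ is independent of the gluing. A half-turn of $G$ or of $B$ extends to the sum, so this class depends only on the classes of $G$ and $B$. Finally, $B\#B'=B'\#B$, and two summands glued into different faces of $G$ can be added in either order. The lemma follows by induction on the number of summands.
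\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: torelli}]
Let $G_1,\dots,G_m$ be the prime summands of $G$. By Lemma \ref{lem: sum}, $\Sigma_G$ is the product of the $\Sigma_{G_i}$. By Lemma \ref{lem: corners}(2), its corners are exactly the corners of the factors.

The corners of $\Sigma_{G_i}$ include its edge vectors, which are connected and span. Every other corner of $\Sigma_{G_i}$ pairs nontrivially with one of them. So the spaces $H_{G_i}\otimes\R$ are the spans of the connected components of the set of corners. An equivalence therefore matches the prime summands of $G'$ with those of $G$, and restricts to an equivalence on each. Proposition \ref{prop: prime} and Lemma \ref{lem: slide} finish the proof.
\end{proof}

\subsection{The classification and its consequences}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Half-turns and reflection preserve the isotopy class by Proposition \ref{prop: isotopy}. Conversely, an isotopy gives an equivalence from $G'$ or $\overline{G'}$ to $G$ by Proposition \ref{prop: sheaves}. Theorem \ref{thm: torelli} then applies.
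\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: consequences}]
Under the hypothesis of (1), every 4-cycle of $G$ bounds two faces. Every half-turn therefore returns $G$ itself, and Theorem \ref{thm: main} gives the claim. Fullerene graphs are cyclically 5-edge-connected \cite{Doslic}, so their duals satisfy the hypothesis.

For (2), let $B$ be dual to a chiral fullerene, such as the icosahedral one with 140 vertices. Put $G=B\#B$ and $G'=B\#\overline B$. The chromatic polynomials agree, since each graph consists of two copies of $B$ glued along a triangle. Both varieties are isomorphic to $X_B\times X_B$.

An isotopy would give an equivalence from $G'$ or $\overline{G'}$ to $G$. Both of these have $\overline B$ as a summand. As in the proof of Theorem \ref{thm: torelli}, $\overline B$ would then be related to $B$ by half-turns. This forces $\overline B=B$, contrary to our choice.
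\end{proof}

\end{document}
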